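\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem{defin}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{The order of fluctuations in planar Euclidean first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In planar first-passage percolation (FPP), the passage time between two points at distance $n$ is predicted to have variance of order $n^{2/3}$. We prove this, with upper and lower bounds that match up to a constant factor, for the Euclidean model of Howard and Newman with any exponent $\alpha\ge2$. We also show that in a cylinder of width $n^\zeta$, for every $0<\zeta<2/3$, the variance has order $n^{1-\zeta/2}$ and the fluctuations are Gaussian. The method is to cut the plane along the interface between two competing clusters, pull the two sides apart, and fill the gap with new points.
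\end{abstract}

\section{Introduction}

\subsection{Background}

Let $\omega$ be a Poisson process of unit intensity on $\mathbb R^2$ and fix $\alpha>1$. A path from $u$ to $v$ is a sequence of vertices $u=q_0,q_1,\dots,q_k=v$ with $q_1,\dots,q_{k-1}\in\omega$. Its cost is $\sum_i|q_i-q_{i-1}|^\alpha$. The passage time $T(u,v)$ is the least cost of such a path, and a minimizer is a geodesic. This is the Euclidean FPP model of Howard and Newman \cite{HN1,HN2}. (They first move $u$ and $v$ to the nearest points of $\omega$. The resulting change in $T$ has a stretched exponential tail, uniformly in $u$ and $v$, so our results hold for both conventions.)

Write $T_n=T((0,0),(n,0))$. Then $T_n/n$ tends to a constant $\mu>0$, and the basic problem is to find the size of the random correction. The Kardar--Parisi--Zhang prediction, for this model and for i.i.d.\ edge weights on $\mathbb Z^2$ alike, is that it has order $n^\chi$ with $\chi=1/3$, and that geodesics wander a distance $n^{2/3}$. See \cite{ADH} for a survey. The prediction is a theorem for some exactly solvable directed models \cite{J,CG,BCS}.

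On $\mathbb Z^2$, Newman and Piza \cite{NP} and Pemantle and Peres \cite{PP} showed that the variance is at least of order $\log n$. Damron, Hanson, Houdr\'e and Xu \cite{DHHX}, and independently Bates and Chatterjee \cite{BC}, proved for general weights that the passage time does not concentrate on any interval of length $o(\sqrt{\log n})$. The paper \cite{DHHX} also gives fluctuations of order at least $n^{(1-\zeta)/2}$ in a cylinder of width $n^\zeta$. Our aim is to find the true order in both settings.

Rotation invariance removes the difficulty of an unknown limit shape. Basu, Sidoravicius and Sly \cite{BSS1} used it to prove concentration at the scale of the standard deviation, and to relate that scale to the wandering of geodesics. Their results do not identify the scale. The Wehr--Aizenman inequality \cite{WA} and the scaling relation lead to $\chi\ge1/5$. In the other direction, $\Var T_n=O(n/\log n)$ for Euclidean FPP \cite{BDG}, and the bound $n^{1-\eps}$ was recently obtained for rotationally invariant Riemannian models \cite{BSS2,AB}.

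\subsection{Main results}

\begin{thm}\label{thm:main}
Let $\alpha\ge2$. There are $c,C,\theta>0$ such that for all large $n$,
\[
cn^{2/3}\le \Var T_n\le Cn^{2/3}.
\]
Moreover, $\PP(|T_n-\mu n|>\lambda n^{1/3})\le Ce^{-\lambda^\theta}$ for all $\lambda>0$, and
\[
\PP(T_n\le\mu n-n^{1/3})\ge c,\qquad \PP(T_n\ge\mu n)\ge c .
\]
\end{thm}

\begin{rem}
With \cite{BSS1}, it follows that $\EE T_n-\mu n$ has order $n^{1/3}$ and that the transversal fluctuation of the geodesic has order $n^{2/3}$.
\end{rem}

\begin{rem}
We use $\alpha\ge2$ to know that geodesics cannot cross without meeting. Rotation invariance is essential, and we do not prove the corresponding statement on $\mathbb Z^2$. Nor do we identify the limit law.
\end{rem}

Let $T_n(\zeta)$ be defined like $T_n$, using only the points of $\omega$ in the cylinder $\mathbb R\times[-n^\zeta,n^\zeta]$.

\begin{thm}\label{thm:cyl}
Let $\alpha\ge2$ and $0<\zeta<2/3$. There are $c,C>0$ such that for all large $n$,
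\[
cn^{1-\zeta/2}\le\Var T_n(\zeta)\le Cn^{1-\zeta/2}.
\]
After centering and division by its standard deviation, $T_n(\zeta)$ converges in law to a standard normal variable.
\end{thm}

\begin{rem}
On $\mathbb Z^2$, Chatterjee and Dey \cite{CD} proved a central limit theorem for $\zeta<1/3$ and conjectured that it persists up to $2/3$. Theorem~\ref{thm:cyl} is the Euclidean version of that conjecture.
\end{rem}

Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:cyl} deduces Theorem~\ref{thm:cyl} from it.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We write points as $z=(t_z,x_z)$ and picture $t$ as height, with $x$ increasing to the right. Put $e=(0,1)$, and let $[z]$ be a nearest point of $\mathbb Z^2$ to $z$.

Geodesics exist, and are a.s.\ unique between fixed points or points of $\omega$ \cite{HN2}. Since $\alpha\ge2$, the open disc having a step of a geodesic as its diameter contains no point of $\omega$. Thus a long step requires a large empty disc, and a.s.\ no two geodesic steps with endpoints in $\omega$ cross. Cutting a step in two lowers its cost. Two paths can always be joined by one extra step, which we call a jump.

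We use the following results of Basu, Sidoravicius and Sly, whose hypotheses are verified for this model in \cite{BSS1}.

\begin{thmA}[\cite{BSS1}]
There are a function $Q:[1,\infty)\to(0,\infty)$ and constants $c,C,\theta>0$ and $\kappa\in(0,1/8]$ such that:
\begin{enumerate}
\item[(i)] $\Var T_r\asymp Q(r)^2$ and $\EE T_r-\mu r\asymp Q(r)$ for large $r$;
\item[(ii)] $\PP(|T_r-\mu r|>\lambda Q(r))\le Ce^{-\lambda^\theta}$ for $r\ge1$ and $\lambda>0$;
\item[(iii)] $c(r/m)^{2\kappa}\le Q(r)/Q(m)\le C(r/m)^{3/4}$ for $1\le m\le r$.
\end{enumerate}
\end{thmA}

Put $w(r)=\sqrt{rQ(r)}$. We will show that
\begin{equation}\label{eq:goal}
Q(n)^2\asymp w(n),
\end{equation}
which is the same as $Q(n)\asymp n^{1/3}$. Set
\[
\eps=\kappa/(4\alpha),\qquad \eta=\kappa/60,\qquad \beta=(1+\kappa)/2 .
\]
We decrease $\theta$ when necessary. The letters $p,p_1$ denote exponents that depend only on $\alpha$, and $p$ may change from line to line. After these exponents we choose a small $\delta>0$, and then a large $A$. Multiplicative constants $c,C$ may depend on $A$, but the exponents do not.

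\subsection{Outline of the proof}

Let $F(\Delta)$ be the passage time from $(0,\Delta)$ to a translation invariant target at height $n$, and let $V(\Delta)=\EE(F(\Delta)-F(0))^2$. As $\Delta$ grows from $0$ to a multiple of $w(n)$, the function $V$ grows to order $Q(n)^2$. So \eqref{eq:goal} says that the slope of $V$ has order one.

To bound this slope from below, we grow a red cluster from $(0,0)$ and a blue cluster from $(0,\Delta)$, as in the competition model of \cite{HP}. We move the blue territory a distance $W$ to the right and fill the gap with new points. The result is again a Poisson process. The best path to the target lies in a single territory, so it survives. Wherever it passes close to the other territory, at what we call a contact, the new points may shorten it. Hence $V(\Delta+W)-V(\Delta)$ controls the number of contacts. Contacts must occur when the two geodesics end at the same point.

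To bound the slope from above, we differentiate in $\Delta$ and integrate by parts. Everything cancels except a term located where the two geodesics merge. This is a Poisson version of a cancellation found by Gu and Quastel \cite{GQ} for the KPZ equation; see also \cite{GQX} for the directed landscape. In solvable models, the role of \eqref{eq:goal} is played by the variance identities of \cite{CG,BCS}.

Both arguments have errors at places where $\omega$ is irregular. Such places are rare, but contacts are rare as well, and might favor them. The main work is to exclude this. Step 1 defines a radius of irregularity. Step 2 describes the geometry near a regular contact. Step 3 bounds the number of contacts, weighted by a power of their radius, in terms of a small multiple of itself. Step 4 deduces \eqref{eq:goal}.

\subsection{Step 1. Uniform estimates and definition of regular sites.}

The first two lemmas are close to estimates in \cite{BSS1}. We derive them from Theorem A in the form that we need.

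\begin{lem}\label{lem:unif}
For $r\ge1$, the variable
\[
\sup_{u,v\in B(0,20r)}\frac{\big|T(u,v)-\mu|u-v|\big|}{Q(r)\,\big(1+(|x_u|+|x_v|)/w(r)\big)^{\eta}}
\]
exceeds $\lambda$ with probability at most $Ce^{-\lambda^\theta}$. Consequently, a geodesic to a point or a line at distance $r$ leaves the $\lambda w(r)$-neighborhood of the shortest segment with probability at most $Ce^{-\lambda^\theta}$.
\end{lem}

\begin{proof}
We may use the nearest-point convention, for which the triangle inequality is exact. Put $r_i=2^{-i}r$. Suppose first that $u,v$ lie in an $r\times w(r)$ rectangle and $t_v-t_u\ge r/2$. For $5\le i\le\log_2r$, choose $u_i\in r_i\mathbb Z\times w(r_i)\mathbb Z$ at a height between $2r_i$ and $3r_i$ above $u$, and within $w(r_i)$ of it horizontally. Choose $v_i$ below $v$ in the same way.

By (iii), at most $C^i$ links $[u_{i+1},u_i]$ can occur, and the length of each exceeds its height by at most $CQ(r_i)$. By (ii), outside an event of probability $Ce^{-\lambda^\theta}$, every link has passage time within $C\lambda i^{1/\theta}Q(r_i)$ of $\mu$ times its height. The same holds for the $v_i$ and for $[u_5,v_5]$. These errors sum to $C\lambda Q(r)$, which bounds $T(u,v)$ from above. Chains placed below $u$ and above $v$ bound it from below.

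In general, the pairs at distance about $r_i$ with abscissas at most $2^kw(r)$ are covered by $C^{i+k}$ rotated rectangles of this kind, at scale $r_i$. A union bound gives the first claim. A deviation $\lambda w(r)\le r$ lengthens a segment by $c\lambda^2Q(r)$, which gives the second. Larger deviations are excluded by the first claim at larger scales.
\end{proof}

\begin{lem}\label{lem:fast}
For each $M\ge1$ there is $c>0$ with the following property. If $r$ is large and $r/4\le|u-v|\le2r$, then with probability at least $c$ some path from $u$ to $v$ stays within $w(r)/M$ of $[u,v]$, has steps of length at most $r^\eps$, and costs at most $\mu|u-v|-MQ(r)$.
\end{lem}

\begin{proof}
We first show that for some $c>0$ and all large $\ell$,
\begin{equation}\label{eq:seed}
\PP(T_\ell\le\mu\ell-cQ(\ell))\ge c .
\end{equation}
Otherwise $(T_\ell-\mu\ell)_-/Q(\ell)\to0$ in probability along a sequence. Write $Q,w$ for $Q(\ell),w(\ell)$. Fix a large $k$, then a small $\gamma$, and cut the plane into slabs of height $\ell'=(1-2\gamma)\ell$.

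Take $u,v$ on opposite sides of one of the first $k$ slabs, with abscissas at most $kw$. This pair can be prolonged to a pair at distance exactly $\ell$, chosen from a list of $(k/\gamma)^C$ pairs. By Lemma~\ref{lem:unif} at scale $\gamma\ell$, with high probability every prolongation makes an error of at most $\gamma^\kappa Q$. Thus, far along the sequence, with probability at least $0.9$ all such pairs satisfy $T(u,v)\ge\mu|u-v|-Q/k$.

With probability at least $0.9$, the geodesic for $T_{k\ell'}$ stays in $|x|\le kw$ and costs at most $\mu k\ell'+Ck^{3/4}Q$. On both events, the abscissas $x_i$ at which it first reaches the heights $i\ell'$ satisfy $\sum(x_{i+1}-x_i)^2\le Ck^{3/4}w^2$. Hence $\sum|x_{i+1}-x_i|\le Ck^{7/8}w$. If we round them to intervals of length $c_0w$, only $e^{o(k)}$ sequences can arise, and each changes interval $o(k)$ times.

Call a slab slow over an interval if every crossing that starts and ends in that interval costs at least $\mu\ell'+c_0Q$. By (i), (ii) and a prolongation of fixed small length, this has probability at least $c_0$ when $c_0$ is a small constant. Slabs at distance three or more are independent once crossings are confined to the neighboring slabs, and this confinement changes probabilities by $o(1)$ as $\ell\to\infty$. So with high probability each of the $e^{o(k)}$ sequences meets $ck$ slow slabs. The geodesic then costs at least $\mu k\ell'+c'kQ$, a contradiction for large $k$.

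By Lemma~\ref{lem:unif}, we may require in \eqref{eq:seed} that the path stay within $Cw(\ell)$ of its segment and have steps at most $\ell^\eps/2$. The existence of such a path is an increasing event. Divide $[u,v]$ into $k$ equal pieces and apply the Harris inequality. The total saving is at least $ckQ(r/k)\ge c'k^{1/4}Q(r)$, and the jumps cost $o(Q(r))$. Now take $k$ large.
\end{proof}

From now on the radii $m,\rho,R$ are powers of two.

\begin{defin}
Let $z\in\mathbb Z^2$. The ball $B(z,m)$ is \emph{tame} if $B(z,10m)$ contains at most $m^3$ points of $\omega$ and no empty disc of radius $m^\eps$, and if passage times computed with the points of $B(z,10m)$ alone are within $m^{4/5}$ of $\mu|u-v|$ for all $u,v\in B(z,m)$.

It is \emph{calm} if no empty disc of radius $3m^\eps$ meets it, and $|T(u,v)-\mu|u-v||\le2m^{4/5}$ for all $u,v\in B(z,m)$.
\end{defin}

Tameness is a local property, and by Lemma~\ref{lem:unif} it fails with probability at most $Ce^{-m^c}$. If $m$ is large and $B(z,m')$ is tame for all $m'\ge m$, then $B(z,m)$ is calm. Indeed, tameness of the smallest ball containing a geodesic between points of $B(z,m)$ shows that this geodesic stays in $B(z,10m)$.

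The next lemma is Newman's straightness argument \cite{N}.

\begin{lem}\label{lem:straight}
Suppose that $m_*$ is large and $B(z,m)$ is calm for all $m\ge m_*$. Let a path from $u\in B(z,m_*)$ to $v$ cost at most $T(u,v)+m_*^{4/5}$. Then for every $m\ge m_*$, its vertices in $B(z,m)$ lie within $Cm^{9/10}$ of $[u,v]$.
\end{lem}

\begin{proof}
If $q,q'\in B(z,m)$ are vertices in this order, then $|u-q|+|q-q'|-|u-q'|\le Cm^{4/5}$. So the path does not return to $B(z,m)$ after leaving $B(z,Cm)$. Also, the directions from $u$ to vertices at distances about $m$ and $2m$ differ by at most $Cm^{-1/10}$. Sum over dyadic scales.
\end{proof}

We also need control at the finer scale $Q$. In coordinates centered at $y\in\mathbb Z^2$, let
\[
S_j=\{2^{j-2}\le-t\le2^{j+2},\ |x|\le2^j\}.
\]
Let $T^{(j)}$ be the passage time computed with the points within $2^{j-3}$ of $S_j$, and put
\[
b_j=2^j\wedge\sup_{u,v\in S_j}\frac{\big|T^{(j)}(u,v)-\mu|u-v|\big|}{Q(2^j)\big(1+(|x_u|+|x_v|)/w(2^j)\big)^\eta}.
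\]
If $j$ is large and all $B(y,m)$ with $m\ge2^j$ are calm, then $T^{(j)}=T$ on $S_j$ by Lemma~\ref{lem:straight}. Lemma~\ref{lem:unif} therefore gives $\sup_j\EE\exp(b_j^\theta)<\infty$. The $b_j$ in any residue class modulo $6$ are independent.

\begin{defin}
Fix large constants $m_0,m_1,K_*$. The event $\Bad(y,m)$ occurs if $m\le m_0$ or one of the following holds.
\begin{enumerate}
\item[(a)] Some $B(z,m')$ with $z\in B(y,m)$ and $m^\eps\le m'\le m$ is not tame.
\item[(b)] A connected union of balls that are not tame, with radii in $[m_1,m/100]$, crosses $B(y,m)\setminus B(y,m/2)$.
\item[(c)] $\sum_{2^j\le m}b_j^\theta>K_*\log m$.
\end{enumerate}
Let $R(y)$ be the largest $m$ for which $\Bad(y,m)$ occurs.

The site $y$ is \emph{$\rho$-regular} if, for every $m\ge\rho$, all balls $B(z,m')$ with $z\in B(y,m)$ and $m'\ge m^\eps$ are calm, and $\sum_{\rho\le2^j\le m}b_j^\theta\le K_*\log m$.
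\end{defin}

The constant $m_0$ is chosen last. It only ensures that all scales considered below are large.

\begin{prop}\label{prop:bad}
The event $\Bad(y,m)$ depends only on $\omega\cap B(y,20m)$. For suitable $m_1$ and $K_*=K_*(A)$, its probability is at most $Cm^{-A}$.

If $R(y)<\rho$, then $y$ is $\rho$-regular. If $R(y)\le s$ and $\omega$ is changed arbitrarily in $B(y,s)$, then every passage time changes by at most $Cs^\alpha$, and $y$ is $s^p$-regular afterwards.
\end{prop}

\begin{proof}
Event (a) has stretched exponentially small probability. For (c), apply the exponential Markov inequality to each residue class.

For (b) we use the renormalization of \cite{G}. Let $\pi(m)$ be its probability. A crossing either uses a ball of radius at least $m/6400$, or produces two events of type (b) and radius $m/64$ with distant centers, among boundedly many choices. Hence $\pi(m)\le C\pi(m/64)^2+Ce^{-m^c}$. Since $\pi(m)=0$ for $m<100m_1$, the function $\pi$ decays stretched exponentially when $m_1$ is large.

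That $R(y)<\rho$ implies regularity follows from the definitions. For the last claim, geodesic steps that meet $B(y,s)$ have length at most $Cs$ in both configurations, because larger empty discs are excluded. A geodesic of either configuration can therefore jump over everything between its first and last visits to $B(y,s)$, at cost $Cs^\alpha$. At radii above a power of $s$, the slack between tame and calm absorbs this change, and the $b_j$ are unaffected.
\end{proof}

\subsection{Step 2. Competition and shortcuts.}

Fix a large $n$. The \emph{target} $\mathcal T$ is one of two subsets of the line $t=n$. The \emph{full} target is the whole line. The \emph{sparse} target is a Poisson process of intensity $1/w(n)$ on it, independent of $\omega$. Steps 2 and 3 apply to both. Put
\[
F(\Delta)=\inf_{z\in\mathcal T}T((0,\Delta),z),\qquad D=F(\Delta)-F(0),\qquad V(\Delta)=\EE D^2 .
\]
Then $\EE D=0$. By Lemma~\ref{lem:unif}, $|F(\Delta)-\mu n|/Q(n)$ has a stretched exponential tail. In particular,
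\begin{equation}\label{eq:Vbound}
\sup_\Delta V(\Delta)\le CQ(n)^2 .
\end{equation}
We consider $\Delta$ between $\Delta_0=n^{1/100}$ and $\Delta_1=n^\delta w(n)$, and write $a=(0,0)$ and $b=(0,\Delta)$.

Let $\mathcal G$ be the event that $R(y)\le n^\delta$ and $|T(u,v)-\mu|u-v||\le n^\delta Q(n)$ for all $y,u,v\in B(0,10n)$, and that $\mathcal T$ has no gap longer than $n^{\delta/2}w(n)$ in $|x|\le n$. For large $A$ we have $\PP(\mathcal G^c)\le n^{-100}$. All the local scales $\rho,r,W$ used below are at most $n^{p\delta}$. We take $\delta$ so small that $n^{p\delta}\le\min(n^{1/10000},Q(n)^{1/2})$.

Fix a handicap $\sigma\in\mathbb R$. A point $z\in\mathbb R^2$ is \emph{red} if $\sigma+T(a,z)\le T(b,z)$, and \emph{blue} otherwise. Every vertex of a geodesic from $a$ to a red point is red, apart possibly from $a$ itself. The same holds for $b$ and blue.

A \emph{competing path} runs from $a$ or $b$ to $\mathcal T$. Its value is its cost, plus $\sigma$ if it starts at $a$. The \emph{winner} is the one of least value, namely $\min(\sigma+F(0),F(\Delta))$. The \emph{excess} of a competing path is its value minus this minimum.

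\begin{defin}
A site $y\in\mathbb Z^2$ is a \emph{$\rho$-near-contact} if $B(y,\rho)$ contains points of both colors and a vertex of a competing path of excess at most $\rho$. It is a \emph{$\rho$-contact} if that path can be taken to be the winner.
\end{defin}

Call a point \emph{steep} if it has height at least $\Delta$ and is seen from both $a$ and $b$ at an angle at most $Cn^{-1/1000}$ from the vertical.

\begin{lem}\label{lem:order}
The following hold on $\mathcal G$.
\begin{enumerate}
\item Every point within $n^{p\delta}$ of a $\rho$-near-contact is steep.
\item Let $z$ be red and $z'$ blue, both steep, with $\ell:=x_z-x_{z'}\ge\max(|t_z-t_{z'}|,C)$. Then some ball $B([z],m)$ with $m\ge\ell$ is not calm.
\end{enumerate}
\end{lem}

\begin{proof}
On $\mathcal G$, a competing path of excess at most $n^{p\delta}$ stays within $Cn^{\delta/2}w(n)\le n^{9/10}$ of the upward ray from its starting point. By Lemma~\ref{lem:straight}, for $m\ge n^{1/1000}$,
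\begin{equation}\label{eq:cone}
\text{its vertices within distance $m$ of the start lie within $Cm^{9/10}$ of that ray.}
\end{equation}
At a near-contact $y$, the numbers $\sigma+T(a,y)$ and $T(b,y)$ differ by at most $n^{p\delta}$. So there are such paths from both $a$ and $b$ that pass near $y$. Now \eqref{eq:cone} gives $t_y\ge c\Delta^{10/9}$ and the bound on the angles.

For the second claim, suppose that all these balls are calm. Let $P$ be the geodesic from $a$ to $z$, and $P'$ the geodesic from $b$ to $z'$. Extend each by a downward ray from its start and an upward ray from its end. The two curves exchange sides, so they intersect. Apply Lemma~\ref{lem:straight} around $z$ at scales above $\ell$, and around $a$ at scales above $\Delta$. It shows that the rays and the first and last steps of either curve miss the other curve. So two steps with endpoints in $\omega$ intersect, and $P$ and $P'$ share a vertex. That vertex would have both colors.
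\end{proof}

Near a regular site, we can find one scale at which the geodesics behave typically, with no logarithmic loss.

\begin{lem}\label{lem:scale}
There is a constant $K_0$ with the following property. On $\mathcal G$, let $y$ be a $\rho$-regular $\rho$-near-contact, and center the coordinates at $y$. There is $r=2^j\in[\rho^{8/\eps},\rho^{16/\eps}]$ such that $b_j\le K_0$ and, for each geodesic from $a$ or $b$ to a point $q\in B(y,\rho)$, every vertex $z$ with $t_z\ge-2r$ satisfies
\begin{align}
|x_z|&\le K_0r^\eps+K_0\min\big(w(r)(|t_z|/r)^\beta,\ |t_z|^{9/10}\big),\label{eq:arm}\\
T(z,q)&\ge\mu|t_z|-K_0Q(r).\label{eq:armcost}
\end{align}
\end{lem}

\begin{proof}
Write $\rho=2^J$, $L=24/\eps$ and $w_i=w(2^i)$. The bound with $|t_z|^{9/10}$ follows from Lemmas~\ref{lem:straight} and~\ref{lem:order}.

For $2J\le i\le5LJ$, let $z_i$ be the first vertex above height $-2^i$. Let $d_iw_i$ be the maximum of $|x|$ between $z_{i+1}$ and $z_{i-1}$. This part of the geodesic lies in $S_i$. By the definition of $b_i$, it stays within $Ce_iw_i$ of its chord, where $e_i=(1+b_i)^{1/2}(1+d_i)^{\eta/2}$. In particular, the slopes of $[z_{i+1},z_i]$ and $[z_i,z_{i-1}]$ differ by at most $Ce_iw_i2^{-i}$.

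At the top of the range the slope is at most $C2^{-LJ/2}$, by Lemma~\ref{lem:straight}. At the bottom, $|x|\le C\rho^2$. Summing twice and using (iii), we obtain for $i\in I:=[4J,LJ]$
\[
d_i\le C+C\sum_k e_k\frac{w_k}{w_i}\min(1,2^{i-k})\le C+C\sum_k2^{-\kappa|i-k|}e_k .
\]
For $j\in[LJ/3,2LJ/3]$ put
\[
\tilde d_j=\max_{i\in I}2^{-\kappa|i-j|/2}(1+d_i),\qquad \tilde b_j=\max_{i\in I}2^{-\kappa|i-j|/2}(1+b_i).
\]
If $k\notin I$, then $|k-j|\ge LJ/6$. The crude bounds $d_k\le2^k$ and $b_k\le Ck^{1/\theta}$ then give $2^{-\kappa|k-j|/2}e_k\le C$, by the choice of $\eta$. Hence $\tilde d_j\le C+C(\tilde b_j\tilde d_j)^{1/2}$, that is, $\tilde d_j\le C\tilde b_j$.

Regularity gives $\sum_j\tilde b_j^\theta\le CJ$, so $\tilde b_j\le C$ for some $j$ in this range. This $j$ does not depend on the geodesic. Put $r=2^j$. For $4J\le i\le j+1$ we get $d_iw_i\le Cw(r)2^{-\beta(j-i)}$, and scales below $\rho^4\le r^\eps$ are covered by the first term of \eqref{eq:arm}. Finally, each piece from $z_{i+1}$ to $z_i$ costs at least $\mu$ times its height, minus $Cb_i(1+d_i)^\eta Q(2^i)$. These errors sum to at most $CQ(r)$, which gives \eqref{eq:armcost}.
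\end{proof}

We now construct the shortcuts. Given $K$, $r$ and $\xi\in\mathbb Z^2$ with $|t_\xi+r|\le r/3$ and $|x_\xi|\le Kw(r)$, let $\mathcal D(r,\xi)$ be the set of points of $B(0,2r)$ with $t_\xi<t<0$ and
\[
x>Kr^\eps+\min\Big(x_\xi+Kw(r)\frac{t-t_\xi}{r},\ Kw(r)(|t|/r)^\beta,\ K|t|^{9/10}\Big).
\]
Let $H(r,\xi)$ be the increasing event that some chain of points of $\omega\cap\mathcal D(r,\xi)$ leads from $B(\xi,10r^{3\eps})$ to $B(0,10r^{3\eps})$ at cost at most $\mu|t_\xi|-MQ(r)$.

\begin{lem}\label{lem:route}
For all $K$ and $M$ there is $c>0$ such that $\PP(H(r,\xi))\ge c$ for all large $r$ and all such $\xi$.
\end{lem}

\begin{proof}
Let $K'$ be a large multiple of $K$. For $i\ge3$, until $r_i=2^{-i}r$ drops below $r^{3\eps}$, put $h_i=\min(r_i,K'2^{-\beta i}w(r))$. Consider the polygon through the points $\xi+(r_i,h_i)$ and then the points $(-r_i,h_i)$. The region $\mathcal D(r,\xi)$ contains the $h_i/10$-neighborhood of each link of index $i$, and the $w(r)$-neighborhood of the middle link. The length of the polygon is at most $|t_\xi|+C\sum h_i^2/r_i\le|t_\xi|+CQ(r)$, since $\beta>1/2$.

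Apply Lemma~\ref{lem:unif} to the links of index $i$ with $\lambda_i=\min(K'2^{\kappa i},r_i^{1/10})$. For large $K'$, with probability at least $1/2$, all their geodesics stay in the stated neighborhoods, have steps at most $r^\eps$, and cost at most $\lambda_iQ(r_i)$ more than $\mu$ times the length. These errors sum to at most $CQ(r)$. On the middle link, apply Lemma~\ref{lem:fast} with a constant large enough to pay for them and save a further $(M+1)Q(r)$. The jumps cost $o(Q(r))$. The Harris inequality completes the proof.
\end{proof}

We fix $K$ to be a large multiple of $K_0$, and then $M$ large in terms of $K$. A jump of length $Cr^{3\eps}$ costs $o(Q(r))$, by the choice of $\eps$.

\subsection{Step 3. Counting contacts.}

For a random quantity $Z$ that depends on $\Delta$ and $\sigma$, write
\[
\langle Z\rangle=\int_{\Delta_0}^{\Delta_1}\int_{-n}^n\EE[Z\,\mathbf 1_{\mathcal G}]\,d\sigma\,d\Delta .
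\]
Define
\begin{align*}
\Phi_R&=\big\langle\#\{y: R(y)=R,\ y\text{ is an $R^2$-near-contact}\}\big\rangle,\\
N_\rho&=\big\langle\#\{y: y\text{ is a $\rho$-regular $\rho$-contact}\}\big\rangle .
\end{align*}
The sum $\Phi=\sum_RR^{8+\alpha}\Phi_R$ is finite, and only $R\le n^\delta$ contribute to it.

\begin{prop}\label{prop:count}
For either target, $\Phi\le CQ(n)^2$.
\end{prop}

We first describe the operation of opening the plane. Fix $W>0$. Let $\varphi(z)=z$ if $z$ is red and $\varphi(z)=z+We$ if $z$ is blue. Let $g(z)=\min(\sigma+T(a,z),T(b,z))$. When two points have the same image, call the one with the larger value of $g$ \emph{lost}; in case of a tie, the blue one is lost. Let $\mathcal K$ be the set of points of the plane that are not lost. With $\tilde\omega$ an independent copy of $\omega$, put
\[
\omega'=\varphi(\omega\cap\mathcal K)\cup\big(\tilde\omega\setminus\varphi(\mathcal K)\big).
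\]
The full target is left as it is. For the sparse target, let $x_*$ be the largest $x\in[-2\Delta_1,2\Delta_1]$ for which $(n,x)$ is red, or $-2\Delta_1$ if there is none. We obtain $\mathcal T'$ by moving the points to the right of $x_*$ by $We$, and filling $(x_*,x_*+W]$ independently.

\begin{lem}\label{lem:open}
The pair $(\omega',\mathcal T')$ has the law of $(\omega,\mathcal T)$.
\end{lem}

\begin{proof}
The set $E_s=\{g\le s\}$ is a union of discs around $a$, $b$ and the points $q\in\omega$ with $g(q)<s$. It grows continuously and is determined by the points already found. The same is true of the color of a point, and of whether it is lost, at the time when it is reached. So for bounded, compactly supported $f\ge0$,
\[
\exp\Big(-\sum_{z\in\omega\cap\mathcal K\cap E_s}f(\varphi(z))+\int_{\mathcal K\cap E_s}(1-e^{-f(\varphi(z))})\,dz\Big)
\]
is a bounded martingale in $s$ with mean one. On $\mathcal K$, the map $\varphi$ is injective and preserves area. Let $s\to\infty$ and integrate out $\tilde\omega$. This gives $\EE\exp(-\sum_{\omega'}f)=\exp(-\int(1-e^{-f}))$. Finally, $x_*$ depends only on $\omega$, so given $(\omega,\tilde\omega)$ the set $\mathcal T'$ has the law of $\mathcal T$.
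\end{proof}

\begin{lem}\label{lem:gain}
If $100\rho^{16/\eps}\le W\le n^{p\delta}$, then $N_\rho\le C\rho^p\big(WQ(n)^2+\Phi/W\big)$.
\end{lem}

\begin{proof}
Let $U(\Delta,\sigma)=\EE\min(\sigma+F(0),F(\Delta))$. Since $\EE D=0$, we have
\[
\int\big(\min(\sigma,0)-\EE\min(\sigma,D)\big)\,d\sigma=V(\Delta)/2 .
\]
Therefore $\int(U(\Delta,\sigma)-U(\Delta+W,\sigma))\,d\sigma=(V(\Delta+W)-V(\Delta))/2$.

Let $Z$ be the value of the winner in $(\omega,\mathcal T)$, minus the value of the winner in $(\omega',\mathcal T')$ with starting points $a$ and $b+We$. Integrate the last identity over $\Delta$, and use Lemma~\ref{lem:open} and \eqref{eq:Vbound}. The contributions of $\mathcal G^c$ and of $|\sigma|>n$ are $o(1)$, so
\begin{equation}\label{eq:budget}
\langle Z\rangle\le CWQ(n)^2 .
\end{equation}
We bound $Z$ from below on $\mathcal G$ by modifying the image of the winner. We describe this for a red winner. The blue case is its mirror image, translated by $We$, except for the loss at the target.

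\medskip\noindent\emph{Lost vertices.} We jump over each maximal run of lost vertices of the winner. If $z$ is one of them, then $z-We$ is blue. By Lemma~\ref{lem:order}, some ball of radius at least $W$ around $[z]$ is not tame. The largest such ball contains both steps at $z$, so these balls form a connected set along the run.

Let $y=[z]$ for one vertex $z$ of the run. Then $R(y)\ge W$, and $y$ is an $R(y)^2$-near-contact. Since (a) and (b) fail at all radii above $R(y)$, the run and its two neighbors lie in $B(y,4R(y))$. Hence one jump of cost $CR(y)^\alpha$ passes all the runs attached to $y$. The total contribution of these jumps to $\langle Z\rangle$ is at least
\begin{equation}\label{eq:loss}
-C\sum_{R\ge W}R^\alpha\Phi_R\ge-C\Phi/W .
\end{equation}

\medskip\noindent\emph{The sparse target.} The endpoint of the winner moves with it, unless it is blue and lies to the left of $x_*$. In that case we change the last step, at a cost of at most $n^{p\delta}$. By Lemma~\ref{lem:order}, this requires a target point within $Cn^\delta$ of $x_*$, which has probability at most $Cn^\delta/w(n)$ given $\omega$. It also requires $|\sigma|\le Cn^\delta Q(n)$, since both colors are then near the endpoint. The total cost is at most $n^{p\delta}\Delta_1Q(n)/w(n)\le Q(n)^2$.

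\medskip\noindent\emph{Shortcuts.} Let $y$ be a $\rho$-regular $\rho$-contact, with coordinates centered at $y$, and take $r$ from Lemma~\ref{lem:scale}. Let $P$ be the winner up to a vertex $q\in B(y,\rho)$. Both $P$ and a geodesic from $b$ to a blue point of $B(y,\rho)$ satisfy \eqref{eq:arm}. By Lemma~\ref{lem:order}, no red point of $B(y,3r)$ with $-2r\le t\le0$ lies more than $Cr^\eps$ to the right of a vertex of that blue geodesic at nearly the same height. So all these red points satisfy the upper bound on $x$ in \eqref{eq:arm}, with a larger constant $K_1$.

Among the red points of $\omega$ with $|t+r|\le r/2$ and $|x|\le r$, let $\xi$ maximize $x-64K_1w(r)(1+t/r)^2$. Comparison with a vertex of $P$ near height $-r$ gives $|t_\xi+r|\le r/4$ and $|x_\xi|\le2K_1w(r)$. Every red point nearby is within $Cr^\eps$ of a red point of $\omega$. By maximality, those with $t_\xi\le t\le0$ satisfy
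\[
x\le x_\xi+64K_1w(r)(t-t_\xi)/r+Cr^\eps .
\]
Thus $\mathcal D(r,[\xi])$ contains no red point. Lemma~\ref{lem:order} also shows that $B(y,10r)-We$ contains no blue point. Hence no red point of $B(y,10r)$ is lost, and $\omega'=\tilde\omega$ on $\mathcal D(r,[\xi])$.

Let $v$ be the first vertex of $P$ above height $-2r$, and let $\pi$ be the geodesic from $v$ to $\xi$. We claim that the vertices of $\pi$ are red until it first rises above height $t_\xi-Cr^\eps$.

To see this, let $P_\xi$ be the geodesic from $a$ to $\xi$. Extend $P$ and $P_\xi$ by vertical rays as in Lemma~\ref{lem:order}, and erase loops. As in that proof, a blue vertex $z$ of the stated part of $\pi$ is joined to $b$ by a geodesic that misses both extended curves. So $z$ lies to the right of both. By uniqueness of geodesics, $P$ and $P_\xi$ separate once, and $\pi$ follows $P$, then avoids both paths, and then follows $P_\xi$. The vertex $z$ belongs to the middle part. That part therefore lies to the right of $P$, and so does the branch of $P_\xi$ on which it ends. Then the branch of $P$ on which it starts lies to the left of $P_\xi$, and so does $z$. This contradiction proves the claim.

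By Lemma~\ref{lem:straight}, the stated part of $\pi$ ends within $Cr^\eps$ of $\xi$. As $b_j\le K_0$, it costs at most $\mu(t_\xi-t_v)+C(K_0)Q(r)$. Suppose that $\tilde\omega\in H(r,[\xi])$. We may then replace the part of $P$ from $v$ to $q$ by this part of $\pi$, the chain in $\tilde\omega$, and two jumps. By \eqref{eq:armcost} and the choice of $M$, this saves at least $Q(r)\ge1$. By Lemma~\ref{lem:route}, it is possible with probability at least $c$, given $(\omega,\mathcal T)$.

A fraction $c\rho^{-p}$ of the $\rho$-regular $\rho$-contacts can be chosen at mutual distance at least $100\rho^{16/\eps}$. Their shortcuts replace disjoint parts of the winner, none of which contains a lost vertex. They are also disjoint from the parts that are jumped over, or else lie inside such a part; in the latter case we make the shortcuts first and jump over each run separately, which multiplies the cost attached to a site $y'$ by at most the number $CR(y')^3$ of points near it. The bound $C\Phi/W$ in \eqref{eq:loss} allows for this factor. So the savings add, and
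\[
\langle Z\rangle\ge c\rho^{-p}N_\rho-C\Phi/W-Q(n)^2 .
\]
Compare this with \eqref{eq:budget}.
\end{proof}

The second inequality says that irregular near-contacts are much less common than regular contacts of a somewhat larger radius.

\begin{lem}\label{lem:decouple}
There is an exponent $p_1$ such that $\Phi_R\le CR^{p-A}N_{R^{p_1}}+n^{-50}$.
\end{lem}

\begin{proof}
Fix $\Delta,\sigma$ and $y$, and center the coordinates at $y$. Let $E$ be the event that $\mathcal G$ occurs, $R(y)=R$, and $y$ is an $R^2$-near-contact. On $E$, choose a competing path of excess at most $R^2$ with a vertex $q\in B(y,R^2)$. We may assume that it is a geodesic up to $q$. Take $r$ from Lemma~\ref{lem:scale} with $\rho=R^2$, and let $\xi=[v]$, where $v$ is the first vertex above height $-r$. There are at most $R^p$ possible pairs $(r,\xi)$. Let $E_{r,\xi}$ be the part of $E$ on which a given pair is chosen.

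Let $E'$ be the event that $E_{r,\xi}$ has positive conditional probability, given $\mathcal T$ and the configuration outside $B(y,20R)$. Since $E\subset\Bad(y,R)$, Proposition~\ref{prop:bad} gives
\[
\PP(E_{r,\xi})\le CR^{-A}\,\PP(E').
\]
By the Harris inequality and Strassen's theorem, there is a configuration $\omega^*\supset\omega$ with law $\PP(\cdot\mid H(r,\xi))$ that agrees with $\omega$ outside $B(y,2r)$. We claim that on $E'$, the site $y$ is an $R^{p_1}$-regular $R^{p_1}$-contact for $\omega^*$.

Choose $\omega_0\in E_{r,\xi}$ that agrees with $\omega$ outside $B(y,20R)$. Then $\omega_0$ and $\omega^*$ differ only in $B(y,2r)$, so regularity follows from Proposition~\ref{prop:bad}.

In $\omega^*$, follow the chosen path of $\omega_0$ up to $v$, take the chain provided by $H(r,\xi)$, and rejoin the path after its last visit to $B(y,R^2)$. By \eqref{eq:armcost} this saves at least $Q(r)>R^2$, so it beats the winner of $\omega_0$. The winner of $\omega^*$ must therefore have a vertex in $B(y,2r)$.

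It remains to find both colors. In $\omega_0$, trace the geodesics to a red and a blue point of $B(y,R^2)$ back to vertices at distance about $r^{2\alpha}$ from $y$. These vertices have $g\le g(y)-cr^{2\alpha}$. In both configurations, no point of $B(y,2r)$ is reached before time $g(y)-Cr^\alpha$. So the two vertices keep their colors in $\omega^*$, and the claim follows.

By Lemma~\ref{lem:route}, $\PP(E')$ is at most $C$ times the probability that $y$ is an $R^{p_1}$-regular $R^{p_1}$-contact. Sum over $(r,\xi)$ and $y\in B(0,10n)$, and integrate over $\Delta$ and $\sigma$. The contribution of $\mathcal G^c$ is at most $n^{-50}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Let $W_0\ge100$ be a constant. Apply Lemma~\ref{lem:gain} with $\rho=R^{p_1}$ and $W=W_0\rho^{16/\eps}$, and insert the result in Lemma~\ref{lem:decouple}. This gives
\[
\Phi\le C\Big(\sum_RR^{p-A}\Big)\big(W_0Q(n)^2+\Phi/W_0\big)+1 .
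\]
The series converges because $A$ was chosen after $p$. The constant $C$ does not depend on $W_0$. For large $W_0$, the term containing $\Phi$ can be absorbed in the left side.
\end{proof}

\subsection{Step 4. Matching the two scales.}

\begin{prop}\label{prop:lower}
$w(n)\le CQ(n)^2$.
\end{prop}

\begin{proof}
Use the sparse target. Group the points of the line $t=0$ according to the target point at which their geodesic ends. This is a stationary partition with at most $1/w(n)$ classes per unit length. If $\Lambda$ is the measure of the class of $a$, then mass transport gives $\EE\Lambda^{-1}\le1/w(n)$, so $\EE\Lambda\ge w(n)$. By symmetry and Lemma~\ref{lem:unif}, and since $\Delta_0=o(w(n))$,
\[
\int_{\Delta_0}^{\Delta_1}\PP(\mathcal G,\ \text{the geodesics from $a$ and $b$ have the same endpoint})\,d\Delta\ge w(n)/3 .
\]
On this event, take any $\sigma\in(D-1,D)$. The common endpoint is red, and the geodesic from $b$ has excess at most $1$. The point $b$ is blue: otherwise a competing path from $a$ with small excess would pass near $b$, contrary to \eqref{eq:cone}. So some step of the geodesic from $b$ joins a blue vertex to a red vertex $z$. Then $y=[z]$ is an $R(y)^2$-near-contact. Hence $\sum_R\Phi_R\ge w(n)/3$, and Proposition~\ref{prop:count} applies.
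\end{proof}

\begin{prop}\label{prop:upper}
$Q(n)^2\le Cw(n)$.
\end{prop}

\begin{proof}
Use the full target. Let $G_a(z)$ and $G_b(z)$ be the amounts by which $F(0)$ and $F(\Delta)$ decrease when $z$ is added to $\omega$. These are nonnegative Lipschitz functions of compact support.

Translating a path horizontally does not change its cost, so $\partial_\Delta F(\Delta)=-\sum_{z\in\omega}\partial_{x_z}F(\Delta)$. By the Mecke formula \cite{LP}, for a.e.\ $\Delta$,
\begin{equation}\label{eq:ibp}
\tfrac12V'(\Delta)=\EE\int(D+G_a-G_b)\,\partial_xG_b\,dz=\EE\int\min(G_a,G_b)\,\partial_x(G_b-G_a)\,dz .
\end{equation}
For the second equality, put $G=\min(G_a,G_b)$. The two integrands differ by the $x$-derivative of the compactly supported function
\[
DG_b-\tfrac12G_b^2+\tfrac12G^2+G\,(G_a-G_b)_+ .
\]
The tail bounds for empty discs and for the extent of geodesics show that all these integrals have polynomially bounded moments. In particular $\mathcal G^c$ contributes $o(1)$ after integration over $\Delta$.

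Where $G(z)>0$, both geodesics of $\omega\cup\{z\}$ pass through $z$, and
\[
G_b(z)-G_a(z)=D-u(z),\qquad\text{where } u(z)=T(b,z)-T(a,z).
\]
The derivative of $u$ vanishes a.e.\ where the two geodesics reach $z$ from the same vertex. So the last integrand in \eqref{eq:ibp} vanishes unless $z$ is their first common vertex. We split the integral according to $R([z])$, with a large constant $R_0$.

Where $R([z])\le R_0$, the steps at $z$ have length at most $R_0$, and the integrand is at most $C(R_0)$ in absolute value. By the Mecke formula again, this part is at most $C(R_0)$ times the probability that the geodesics from $a$ and $b$ meet. By Lemma~\ref{lem:unif}, its integral over $\Delta$ is at most $C(R_0)w(n)$.

Now consider the unit square around a site $y$ with $R(y)=R>R_0$. There $G\le R$, since one can jump over $z$. Each of $T(a,z)$ and $T(b,z)$ is a minimum of at most $CR^3$ functions of the form $\text{const}+|z-q|^\alpha$. On a horizontal line, the difference of two such functions has a bounded number of intervals of monotonicity. (The logarithmic derivative of the ratio of their derivatives is rational of bounded degree; apply Rolle's theorem.) So $u$ has at most $CR^6$ intervals of monotonicity on each horizontal segment of the square.

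Change variables to $\sigma=u(z)$. If $u$ crosses the level $\sigma$ at a point $z$ with $G(z)>0$, then both colors occur near $z$. Jumping over $z$ gives a competing path of excess at most $R$. Thus $y$ is an $R^2$-near-contact for this $\sigma$, and the integral over the square is at most $CR^7$ times the measure of the set of such $\sigma$. By Proposition~\ref{prop:count},
\[
V(\Delta_1)-V(\Delta_0)\le C(R_0)w(n)+C\sum_{R>R_0}R^7\Phi_R\le C(R_0)w(n)+CQ(n)^2/R_0 .
\]

Here $V(\Delta_0)\le C\Delta_0^2\le Cw(n)$. On $\mathcal G$, the geodesics for $F(0)$ and $F(\Delta_1)$ lie in disjoint half-planes, so these variables are independent up to an event of probability $o(1)$. For a large constant $M'$ we have $\PP(F(\Delta_1)\ge\mu n-M'Q(n))\ge1/2$, while Lemma~\ref{lem:fast} gives $\PP(F(0)\le\mu n-(M'+1)Q(n))\ge c$. Hence $V(\Delta_1)\ge cQ(n)^2$. Take $R_0$ large.
\end{proof}

The two propositions prove \eqref{eq:goal}, so $Q(n)\asymp n^{1/3}$. The variance and tail bounds of Theorem~\ref{thm:main} are now (i) and (ii). The first lower bound on probabilities is Lemma~\ref{lem:fast}. The second follows from the bound on the mean in (i), together with (ii). \qed

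\section{Proof of Theorem~\ref{thm:cyl}}\label{sec:cyl}

We now know that $Q(r)\asymp r^{1/3}$ and $w(r)\asymp r^{2/3}$. Put $h=n^\zeta$, and divide $[0,n]\times[-h,h]$ into $k\asymp nh^{-3/2}$ blocks of equal height $r\asymp h^{3/2}$. Note that $k\to\infty$ and $kh\asymp n^{1-\zeta/2}$. We show that each block contributes order $h$ to the variance.

\bigskip\noindent{\bf Step 1. One block.} Let $Y_i\sqrt h$ be the sum of the following three quantities, where $u$ ranges over the bottom of block $i$ and $v$ over its top:
\begin{enumerate}
\item the maximum of $|T(u,v)-\mu r|$;
\item the same maximum for the passage time that uses only points of the block;
\item the largest $\alpha$th power of the length of a segment in the cylinder that meets the block and whose diametral disc contains no point of $\omega$ in the cylinder.
\end{enumerate}
We claim that all moments of $Y_i$ are bounded. For the first quantity this is Lemma~\ref{lem:unif}, and for the third it is a bound on empty regions.

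For the second, use the chains from the proof of Lemma~\ref{lem:unif}, choosing the points at scale $m$ at distance at least $cm^{2/3}$ from the sides. Cut a link of height $m$ into about $\min(\lambda,m)^{1/2}$ equal pieces. For $\lambda\le Cm^\alpha$, Lemma~\ref{lem:unif} shows that with probability at least $1-Ce^{-\lambda^c}$, their geodesics stay in the block and join into a path of cost at most $\mu m+C\lambda m^{1/3}$. For larger $\lambda$, a single step suffices. The union bound over links then goes through as before.

\bigskip\noindent{\bf Step 2. The variance.} Let $u$ be the first point at which the cylinder geodesic reaches the bottom of block $i$, and $v$ the last point at which it is at the top. The part between them costs at least $\mu r-Y_i\sqrt h$. If the block is resampled, we can replace this part by a path in the new block. So $T_n(\zeta)$ changes by at most $C(Y_i+Y_i')\sqrt h$, where $Y_i'$ is computed after resampling. The same argument applies to the two unbounded ends of the cylinder, which we resample with the first and last blocks. Burkholder's inequality gives
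\begin{equation}\label{eq:four}
\EE\big(T_n(\zeta)-\EE T_n(\zeta)\big)^4\le C(kh)^2 .
\end{equation}

For the lower bound, group the blocks in threes. Let $H_j$ be the event of Lemma~\ref{lem:fast} for the axis of the middle block of the $j$th group. These events are independent and increasing, and have probability at least $c$. Couple $\omega$ monotonically with a configuration conditioned on $H_j$. Reroute the geodesic through the two outer blocks of the group so that it uses the fast path. This saves at least $(cM-C\sum Y_i)\sqrt h$, where the sum is over the group. For large $M$ it follows that
\[
\EE T_n(\zeta)-\EE[T_n(\zeta)\mid H_j]\ge\sqrt h .
\]
Bessel's inequality for the centered indicators of the $H_j$ gives $\Var T_n(\zeta)\ge ckh$. With \eqref{eq:four}, this proves the variance bounds.

\bigskip\noindent{\bf Step 3. The limit law.} Divide $[0,n]\times[-h,h]$ into $\ell=\lfloor k^{1/4}\rfloor$ equal rectangles. Let $\tau_j$ be the passage time, within the $j$th rectangle, between the midpoints of its bottom and top. These variables are i.i.d., and Step 2 applies to them with $k/\ell$ in place of $k$.

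Joining their geodesics bounds $T_n(\zeta)$ from above. Conversely, the cylinder geodesic contains disjoint crossings of all the rectangles, each staying in its own rectangle. Rerouting a crossing in its first and last blocks makes it start and end at the midpoints. By Step 1,
\[
\EE\Big|T_n(\zeta)-\sum_{j=1}^\ell\tau_j\Big|\le C\ell\sqrt h=o(\sqrt{kh}),
\]
and the same bound holds in $L^2$. By Step 2, the fourth central moment of $\tau_j$ is at most $C(\Var\tau_j)^2$. Lyapunov's central limit theorem completes the proof. \qed

\end{document}
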